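# Rokhlin flows on classifiable C\*-algebras: a complete invariant and its range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify Rokhlin flows up to cocycle conjugacy on all unital, and all stable, stably finite classifiable C\*-algebras. The K-theory, the trace space and the action on traces are arbitrary. The invariant is the induced flow on the Elliott invariant together with the group $K_1^\Delta$ of Gabe and Miller. We also determine its range. This answers two questions of Szabó.

## 1. Introduction

A C\*-algebra is *classifiable* if it is separable, simple, nuclear, $\mathcal Z$-stable and satisfies the UCT. A flow $\alpha$ on a unital or stable algebra $A$ has the *Rokhlin property* if for every $p\in\mathbb R$ there are unitaries $g_n\in\mathcal M(A)$ with
$$\|[g_n,a]\|\to0,\qquad \max_{|t|\le1}\|(\alpha_t(g_n)-e^{2\pi ipt}g_n)a\|\to0\qquad(a\in A).$$
This is the definition of [K96, Sz21]; in the stable case use Lemma 2.1(a). Flows $\alpha,\beta$ are *cocycle conjugate via* $\sigma\in\operatorname{Aut}A$ if $\beta=\sigma\alpha^u\sigma^{-1}$. Here $\alpha^u_t=\operatorname{Ad}u_t\circ\alpha_t$ for a strictly continuous unitary $\alpha$-cocycle $u$.

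### Previous results

- Kishimoto introduced Rokhlin flows [K96]. He constructed them, with prescribed rotation map, on simple monotracial A$\mathbb T$ algebras of real rank zero [K98].
- Szabó [Sz21] classified Rokhlin flows on nuclear $\mathcal O_\infty$-absorbing algebras, which covers the traceless case, and on $KK$-contractible classifiable algebras. Gabe and Szabó [GS] treat general locally compact groups acting on Kirchberg algebras.
- For von Neumann algebras, Rokhlin flows were classified by Masuda and Tomatsu [MT]; see also [HM].
- Gardella [Ga] recently classified strongly outer amenable actions of countable groups with the Haagerup property on unital stably finite classifiable algebras. Flows and non-unital algebras are outside that theorem.
- Gabe and Miller [GM] introduced $K_1^\Delta$, showed that it obstructs cocycle conjugacy, and predicted a role for it in classification.

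Szabó ends the introduction of [Sz21] with three questions. Are Rokhlin flows on TAF algebras classified by their rotation maps? How far does classification extend to finite unital algebras, and to stably projectionless algebras with non-trivial K-theory? When is the Rokhlin property automatic? We answer the first two. We do not address the third.

### The invariant

Gabe and Miller attach to $A$ the natural exact sequence
$$\operatorname{Inv}(A):\qquad K_0(A)\xrightarrow{\ \rho\ }X\xrightarrow{\ \mathrm{Th}\ }K_1^\Delta(A)\longrightarrow K_1(A)\longrightarrow0 .$$
Here $X$ is the ordered space of continuous linear functions on the cone of densely finite traces, so $X=\operatorname{Aff}T(A)$ for unital $A$. The group $K_1^\Delta(A)$ consists of unitary matrices over the Pedersen ideal, modulo homotopies of determinant zero.

We use three facts from [GM, §4]. The invariant is unchanged by full hereditary inclusions. Conjugation by multiplier unitaries acts trivially on it. A unitary path $u$ of determinant $f$ satisfies $[u(1)]-[u(0)]=\mathrm{Th}(f)$.

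An automorphism of $\operatorname{Inv}(A)$ consists of compatible automorphisms of the four terms, the one on $X$ being a linear order automorphism. Its *Elliott part* consists of the components on $K_0$, $X$ and $K_1$.

A family $(\gamma_t)$ of automorphisms, indexed by $[0,1]$ or $\mathbb R$, is *continuous* if:

- $\gamma_0=\mathrm{id}$, and each $\gamma_t$ is trivial on $K_0$ and $K_1$;
- $t\mapsto\gamma_tf$ is continuous for $f\in X$;
- for each $k\in K_1^\Delta(A)$ there is a continuous path $c_t(k)\in X$ with $c_0(k)=0$ and $\gamma_tk-k=\mathrm{Th}(c_t(k))$.

Since $\ker\mathrm{Th}$ is countable, a continuous lift through $\mathrm{Th}$ starting at $0$ is unique. We call this *uniqueness of lifts*. In particular $c_t$ is additive and $c_t(\mathrm{Th}f)=\gamma_tf-f$. A *flow on* $\operatorname{Inv}(A)$ is a continuous one-parameter group. Every flow on $A$ induces one (§4).

### New results

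Let $A$ be a stably finite classifiable C\*-algebra which is unital or stable.

**Theorem A.** *Rokhlin flows $\alpha,\beta$ on $A$ are cocycle conjugate via an approximately inner automorphism if and only if $K_1^\Delta(\alpha_t)=K_1^\Delta(\beta_t)$ for all $t$.*

**Theorem B.** *Rokhlin flows on $A$ are cocycle conjugate if and only if the induced flows on $\operatorname{Inv}(A)$ are conjugate by an automorphism $\Gamma$ whose Elliott part is induced by an automorphism of $A$.*

The proviso on $\Gamma$ involves no dynamics. For unital $A$ it says that $\Gamma$ fixes $[1_A]$ [CGSTW]. For stable $A$ with a non-zero projection it always holds [GM, Theorem 8.10]. For stably projectionless $A$ it belongs to the classification theory of [GL], which we do not use.

**Theorem C.** *A flow $\gamma$ on $\operatorname{Inv}(A)$ is induced by a Rokhlin flow on $A$ if and only if*

**(R)** *for all $x\in K_0(A)$ and $p\in\mathbb R$ there are $k_n\in K_1^\Delta(A)$ with $c_t(k_n)\to pt\,\rho(x)$ uniformly for $t\in[0,1]$.*

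A trace-preserving flow with generator $\delta$ has the *rotation map* $r:K_1(A)\to X$, given by $r[u](\tau)=\frac1{2\pi i}\tau(u^*\delta(u))$.

**Corollary D.**

1. *Suppose $A$ is unital and projections separate its traces, as for TAF algebras. The rotation map is a bijection from cocycle conjugacy classes of Rokhlin flows onto homomorphisms $K_1(A)\to\operatorname{Aff}T(A)$ with dense range, modulo automorphisms of the unital Elliott invariant.*
2. *The classes of Rokhlin flows on an irrational rotation algebra correspond bijectively to the subgroups of $\mathbb R$ isomorphic to $\mathbb Z^2$.*
3. *Suppose $A$ is stable and $\lambda\ne0$. There is a Rokhlin flow with $\tau\circ\alpha_t=e^{\lambda t}\tau$ for all traces $\tau$ if and only if $\rho=0$. It is then unique up to cocycle conjugacy.*

### Method

We use Schafhauser's trace-kernel method [Sc, CGSTW] for paths of homomorphisms. The key computation is that the trace-kernel ideal of a cone has $K_0=0$, while its $K_1$ is a real vector space detected by determinants (§3). Hence paths are classified by determinants alone (§4).

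This gives control of the length of almost central unitary paths (§5). As in Lin's homotopy lemmas, we regard an almost central unitary as a map defined on $C(\mathbb T)\otimes A$. The length control feeds into an Evans–Kishimoto intertwining [EvK], using the circle technique of [K96, Sz21] (§6). For Theorem C we deform a path of automorphisms into a flow (§7).

## 2. Preliminaries

For a C\*-algebra $E$, let $E^\dagger$ be the forced unitization, $U_k(E)$ the group of unitaries in $1+M_k(E)$, and $U(E)=U_1(E)$. Put
$$IE=C([0,1],E),\qquad I_0E=C_0((0,1],E),\qquad E_\infty=\ell^\infty(E)/c_0(E).$$
We regard $E$ as the constants in $IE$ and in $E_\infty$. For a homomorphism $\Phi$ into $(IE)_\infty$, let $\Phi_0$ be its evaluation at $0$. A *short exponential* is a unitary $e^{2\pi ih}$ with $h$ a self-adjoint contraction.

**Until §8, $A$ is stable.** Write $A=D\otimes\mathcal K$, where $T(D)$ is compact and non-empty and every densely finite trace on $D$ is bounded [CE; GM, Example 7.5]. Identify $D$ with $D\otimes e_{11}$. Then $X=\operatorname{Aff}T(D)$.

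Fix an identification $D=D\otimes\mathcal Z^{\otimes\infty}$. Let $\xi_m\in\mathcal M(D)$ be the copy, in the $m$-th factor, of a positive contraction in $\mathcal Z$ with Lebesgue distribution on $[0,1]$ [R]. We also regard $\xi_m$ as $\xi_m\otimes1\in\mathcal M(A)$.

A *coefficient algebra* is an algebra $B=C(Y,M_N(D))$ with $Y$ compact metric. Then $IB$ and $M_k(B)$ are coefficient algebras too. Let $T_B$ be the compact set of traces restricting to states on $C(Y,D)$. The evaluation map $b\mapsto\hat b$ sends $B_{sa}$ onto $\operatorname{Aff}T_B=C(Y,X)$, so it is open.

Put $\|b\|_2=\sup_{\tau\in T_B}\tau(b^*b)^{1/2}$. Let $J_B\subset B_\infty$ be the ideal of $\|\cdot\|_2$-null sequences, and put
$$B^\infty=B_\infty/J_B,\qquad J_B^0=J_{IB}\cap(I_0B)_\infty .$$
A *limit trace* has the form $(b_n)\mapsto\lim_\omega\tau_n(b_n)$, with $\tau_n\in T_B$ and $\omega$ a free ultrafilter.

### Determinants

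Put $L_B=C_0((0,1],\operatorname{Aff}T_B)$. Let $V_B\supset L_B$ be the vector space of all sequences in $L_B$, bounded or not, modulo null sequences. When $Y$ is a point we write $L$ and $V$.

For $u\in U_k(IB)$, let $\operatorname{Det}u\in L_B$ send $t$ to the de la Harpe–Skandalis determinant of $u|_{[0,t]}$. Define $\operatorname{Det}u\in L$ for $u\in U_k(\operatorname{Ped}IA)$ in the same way, using [GM, §3]. In both cases
$$\operatorname{Det}(uv)=\operatorname{Det}u+\operatorname{Det}v,\qquad\operatorname{Det}e^{2\pi ih}=\hat h-\hat h(0).$$

Put $\operatorname{rk}x=\sup_{t,\tau}d_\tau(x(t)^*x(t))$. This is bounded on $M_k(IB)$. It is finite on $M_k(\operatorname{Ped}IA)$, because the elements of finite rank form a dense ideal. Taking logarithms shows that $\operatorname{Det}u$ is indeed continuous in $t$, and that
$$\|\operatorname{Det}u-\operatorname{Det}v\|\le(\operatorname{rk}(u-1)+\operatorname{rk}(v-1))\,\|u-v\|\quad\text{if }\|u-v\|<2. \tag{2.1}$$
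So we obtain homomorphisms $\operatorname{Det}:U_k((IB)_\infty)\to V_B$. For $\Phi:C\to(IB)_\infty$, the map $\operatorname{Det}\circ\,\Phi$ is determined by its values on a dense subset of $U_k(C)$.

### Quoted results

Here $B$ is a coefficient algebra and $C$ is separable and nuclear.

**(Q1)** [CETW, Theorem A and §2, with erratum.] The algebra $B^\infty$ is unital, and the convex hull of the normalized limit traces is dense in $T(B^\infty)$. For separable self-adjoint $S\subset B^\infty$, every unitary in $B^\infty\cap S'$ is $e^{2\pi ih}$ with $h=h^*\in B^\infty\cap S'$ and $\|h\|\le\frac12$. Every continuous affine map $T(B^\infty)\to T(C^\dagger)$ is induced by a unital homomorphism $C^\dagger\to B^\infty$, unique up to unitary equivalence. In particular $K_1(B^\infty)=0$, and limit traces separate $K_0(B^\infty)$.

**(Q2)** [R, ERS.] If $a,b\in(B\otimes\mathcal K)_+$, $b$ is full, and $d_\tau(a)\le\frac12d_\tau(b)$ for all $\tau\in T_B$, then $a\precsim b$.

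**(Q3)** [EK; G16; CGSTW, §5.] Let $0\to J\to E\to C\to0$ be an extension with $J$ separable and stable. Suppose $\overline{xJx^*}$ is stable and full in $J$ for all $x\in E^\dagger\setminus J$. Then the extension is absorbing. Hence it splits if its $KK^1$-class vanishes, and every splitting gives an absorbing representation $C\to\mathcal M(J)$.

**(Q4)** [CGSTW, §5; Sz26, Theorem A.] Let $J$ be separable and stable, and let $\Psi:C\to\mathcal M(J)$ be absorbing. Every class in $KK(C,J)$ is represented by a Cuntz pair $(\Phi,\Psi)$. If $\Phi$ is absorbing and $[\Phi,\Psi]=0$, then $\Phi$ and $\Psi$ are approximately unitarily equivalent by unitaries in $U(J)$.

**(Q5)** [G20, Theorem 4.3; GM, Proposition 8.9.] A homomorphism $C\to B_\infty$ which is unitarily equivalent to all its reindexings is unitarily equivalent, in $\mathcal M(B)_\infty$, to a homomorphism $C\to B$. If two homomorphisms between separable stable algebras are mutually inverse up to approximate unitary equivalence, then each is approximately unitarily equivalent to an isomorphism.

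The next lemma is standard. The two arguments go back to Rørdam and to Phillips.

**Lemma 2.1.** *Let $E=E_0\otimes\mathcal K$.*

*(a) For a contraction $v\in\mathcal M(E)$, a compact set $F\subset E$ and $\varepsilon>0$, there is $w\in U(E)$ with $\|(w-v)a\|\le\|(1-|v|)a\|+\varepsilon$ for $a\in F$.*

*(b) Every class in $K_1(E)$ is represented in $U(E)$. There is a universal $\ell$ such that every $u\in U(E)$ with $[u]=0$ is a product of $\ell$ short exponentials.*

*Proof.* (a) By strict approximation assume $v\in M_k(E_0)$. Then $v\oplus0=n_1n_2$ with $n_i\in M_{2k}(E_0)$ and $n_i^2=0$. So $v$ is the limit of the invertibles $x=(n_1+\delta)(n_2+\delta)$ as $\delta\downarrow0$. Take $w=x|x|^{-1}$, and note that $w-x=w(1-|x|)$.

(b) The first claim is clear. Perturb $u$ to $u_0\in U_k(E_0)$, joined to $u_m=1$ by unitaries with $\|u_j-u_{j+1}\|<1$. The product of
$$\operatorname{diag}(u_0,u_0^*,\dots,u_{m-1},u_{m-1}^*,1)\quad\text{and}\quad\operatorname{diag}(1,u_1,u_1^*,\dots,u_m,u_m^*)$$
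is within $1$ of $u_0\oplus1$. Rotations join each factor to $1$ by a path of length at most $\pi$. ∎

## 3. The trace-kernel ideal of a cone

Let $(\mathcal B,J)$ be either $(B_\infty,J_B)$ or $((IB)_\infty,J_B^0)$. Let $C$ be separable and nuclear and satisfy the UCT.

A homomorphism $\Phi$ from $C$ to $\mathcal B$ or to $\mathcal B/J$ induces a unital homomorphism $\bar\Phi$ from $C^\dagger$ to $B^\infty$, respectively $(IB)^\infty$. Call $\Phi$ *large* if $\inf_\sigma\sigma(\bar\Phi(a))>0$ for every non-zero $a\in C_+^\dagger$, where $\sigma$ runs over the limit traces. If this holds for $a\in C_+$, then $\Phi\oplus0$ is large.

Let $\Theta:C\to\mathcal B/J$ be large, and let $S\subset\mathcal B$ be a separable subalgebra with image $\Theta(C)$. Call a separable subalgebra $J_1\subset J$ *admissible* if $S\cap J\subset J_1$, $SJ_1\subset J_1$, and in $E=S^\dagger+J_1$ we have
$$b\precsim x\quad\text{for all }b\in(J_1)_+,\ x\in E_+\setminus J_1. \tag{3.1}$$

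**Lemma 3.1.** *Every separable subset of $J$ lies in an admissible $J_1$. Admissibility passes to closures of countable increasing unions. If $J_1$ is admissible, then it is stable and (Q3) applies to $0\to J_1\to S+J_1\to C\to0$.*

*Proof.* Let $b\in J$ and $x\in(S^\dagger+J)\setminus J$ be positive contractions. Let $e\in\mathcal B$ be a positive contraction lifting the unit of the tracial sequence algebra, and represent $exe$ by positive contractions $x_n$.

By largeness there is $\eta>0$ with $\liminf_n\min_\tau\tau((x_n-\eta)_+)>0$. In particular $(x_n-\eta)_+$ is eventually full. Also $d_\tau((b_n-\varepsilon)_+)\le\tau(b_n)/\varepsilon\to0$ uniformly in $\tau$. So (Q2) gives $(b_n-\varepsilon)_+\precsim(x_n-\eta)_+$ for large $n$. Hence
$$(b_n-2\varepsilon)_+=r_n^*x_nr_n\quad\text{with}\quad r_n^*r_n\le\eta^{-1}b_n .$$
Thus $b\precsim x$, with witnesses $er\in J$.

It suffices to verify (3.1) for a dense sequence of elements $b$ and for those $x=(x_i-\varepsilon)_+$ outside $J_1$, where $(x_i)$ is dense in $E_+$ and $\varepsilon$ is rational. Adjoining witnesses countably many times proves the first assertion. The same observation proves the second.

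Now let $J_1$ be admissible, $x\in E_+\setminus J_1$ and $H=\overline{xJ_1x}$. By (3.1), $H$ is full in $J_1$. Suppose $b,e\in H_+$ and $eb=b$. Then $x'=(1-e)x(1-e)$ lies in $\overline{xEx}\setminus J_1$ and is orthogonal to $b$. Choose $s\in E$ with $s^*x's\approx b^{1/2}$. Then $r=x'^{1/2}sb^{1/4}\in H$ satisfies $r^*r\approx b$ and $br=0$. So $H$ is stable by the Hjelmborg–Rørdam criterion [HR]. Taking $x=1$ shows that $J_1$ is stable. ∎

Taking $C=0$, we see that Lemma 2.1(b) holds for $J$.

**Proposition 3.2.** *Let $\Psi:C\to\mathcal B$ be large and let $\mu:K_1(C)\to K_1(J)$ be a homomorphism. There is $\Phi:C\to\mathcal B$, equal to $\Psi$ modulo $J$, with $[\Phi(u)\Psi(u)^*]=\mu[u]$ for all $u\in U_k(C)$. If $C=C(\mathbb T,D)$ and $\mu$ vanishes on $K_1(D)$, we can arrange that $\Phi|_D=\Psi|_D$.*

*Proof.* As $K_1(C)$ is countable, $\mu$ factors through $K_1(J_1)$ for some admissible $J_1$. By the UCT it is induced by some $\kappa\in KK(C,J_1)$. By (Q3) and (Q4), $\kappa=[\Phi,\Psi]$ for some $\Phi$. Since $\Phi-\Psi$ takes values in $J_1$, we may regard $\Phi$ as a homomorphism into $\Psi(C)+J_1\subset\mathcal B$.

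In the last case $D$ is a retract of $C$, so we may choose $\kappa$ with $\kappa|_D=0$. The restrictions to $D$ are absorbing by (Q3). By (Q4) and a diagonal argument they are conjugate by a unitary in $U(J)$. Conjugating $\Phi$ by this unitary does not change $[\Phi(u)\Psi(u)^*]$. ∎

**Lemma 3.3.** *Let $(E,J)$ be $(B,J_B)$ or $(I_0B,J_B^0)$. Let $v\in U(E)$ and $f\in\widehat{E_{sa}}$. There are self-adjoint contractions $h_1,\dots,h_m\in E_\infty$ with*
$$v\,e^{2\pi ih_1}\cdots e^{2\pi ih_m}\in U(J),\qquad\sum_j\hat h_{j,n}\to f .$$
*The number $m$ is bounded in terms of $B$ and $\|f\|$ only.*

*Proof.* By (Q1), $v^*=e^{2\pi i\bar h}$ in the tracial sequence algebra, with $\|\bar h\|\le\frac12$. If $E=I_0B$, this bound forces $\bar h(0)=0$. So $\bar h$ lifts to a self-adjoint contraction $h_1\in E_\infty$, and $ve^{2\pi ih_1}\in U(J)$.

Write $f-\hat h_{1,n}=M(\hat a_n^+-\hat a_n^-)$, with positive contractions $a_n^\pm\in E$ and an integer $M$ bounded in terms of $\|f\|$. Up to a null sequence we may assume that $a_n^\pm$ involves only the tensor factors $\mathcal Z$ before the $k(n)$-th.

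Let $\varphi_n$ be $0$ on $(-\infty,0]$, $1$ on $[1/n,\infty)$, and linear in between. Put $q_n^\pm=\varphi_n(a_n^\pm-\xi_{k(n)})\in E$. Under every trace, $\xi_{k(n)}$ is uniformly distributed and independent of $a_n^\pm$. Therefore
$$\|\hat q_n^\pm-\hat a_n^\pm\|\to0,\qquad\|q_n^\pm-(q_n^\pm)^2\|_2\to0 .$$
Thus $e^{2\pi iq^\pm}\in U(J)$. For the remaining $h_j$ take $M$ copies of $q^+$ and $M$ copies of $-q^-$. ∎

**Proposition 3.4.** *We have $K_0(J_B^0)=0$, and $\operatorname{Det}:K_1(J_B^0)\to V_B$ is an isomorphism.*

*Proof.* Write $J=J_B^0$ and $Q=(I_0B)_\infty/J$. The determinant kills exponentials of elements of $M_k(J)$, so it is defined on $K_1(J)$.

The algebra $Q$ is the kernel of the split surjection $(IB)^\infty\to B^\infty$. By (Q1), $K_1(Q)=0$ and limit traces separate $K_0(Q)$.

A projection over $(I_0B)_\infty^\dagger$ lifts to a sequence of paths of projections starting at its scalar part. Each such path is unitarily equivalent to that scalar part. So $K_0((I_0B)_\infty)=0$, and therefore $K_0(J)=0$.

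Let $\bar q\in q_0+M_k(Q)$ be a projection with scalar part $q_0$, and let $h$ be a self-adjoint lift. Up to sign, the exponential map $\partial$ sends $[\bar q]-[q_0]$ to $[e^{2\pi ih}]$, whose determinant is $\widehat{h-q_0}$. So $\operatorname{Det}\circ\,\partial$ is injective. By exactness:

$(*)$ A class in $K_1(J)$ is zero if it has determinant zero and vanishes in $K_1((I_0B)_\infty)$.

Let $v\in U(I_0B)$ with $\|\operatorname{Det}v\|\le1$. Apply Lemma 3.3 with $f=-\operatorname{Det}v$. Since $K_1(I_0B)=0$, $(*)$ shows that the resulting unitary in $U(J)$ has trivial class. It is therefore a product of $\ell$ short exponentials. Passing to a late term of the sequences, we find that $v$ is a product of $m+\ell+1$ short exponentials in $I_0B$. This number is bounded independently of $v$.

Now let $u\in U(J)$ have determinant zero. Applying the last paragraph to the terms of $u$ shows that $u$ vanishes in $K_1((I_0B)_\infty)$. By $(*)$ it vanishes in $K_1(J)$. This proves injectivity.

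For surjectivity, let $(f_n)$ be any sequence in $L_B$. Lemma 3.3 with $v=1$ gives $u_n\in U(I_0B)$ with $\|u_n-1\|_2<1/n$ and $\|\operatorname{Det}u_n-f_n\|<1/n$. ∎

For $J=J_B^0$ we may therefore enlarge any admissible $J_1$, in countably many steps, so that $K_0(J_1)=0$ and $K_1(J_1)$ is a divisible subgroup of $V_B$. The UCT then gives
$$KK(C,J_1)=\operatorname{Hom}(K_1(C),K_1(J_1)),\qquad KK^1(C,J_1)=\operatorname{Hom}(K_0(C),K_1(J_1)). \tag{3.2}$$

**Theorem 3.5.** *Let $\Phi,\Psi:C\to(IB)_\infty$ be large. If $\Phi_0=\Psi_0$ and $\operatorname{Det}\circ\,\Phi=\operatorname{Det}\circ\,\Psi$ on every $U_k(C)$, then $\Phi$ and $\Psi$ are conjugate by a unitary in $U((I_0B)_\infty)$.*

*Proof.* Evaluating determinants on exponentials shows that $\Phi$ and $\Psi$ agree on limit traces. By (Q1), $\operatorname{Ad}\bar v\circ\bar\Phi=\bar\Psi$ for a unitary $\bar v\in(IB)^\infty$. Moreover $\bar v(0)=e^{2\pi i\bar k}$, where $\bar k=(k_n)$ commutes with $\bar\Phi_0(C)$.

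Put $k_n'(t)=\max(0,1-t/\varepsilon_n)k_n$. Choose $\varepsilon_n\to0$ so fast that fixed representatives of a countable dense subset of $\Phi(C)$ are asymptotically constant on $[0,\varepsilon_n]$. Then $\bar k'$ commutes with $\bar\Phi(C)$. Replacing $\bar v$ by $\bar ve^{-2\pi i\bar k'}$, we get $\bar v(0)=1$.

As in Lemma 3.3, $\bar v$ now lifts to $U((I_0B)_\infty)$. Conjugation does not change determinants, so we may assume that $\Phi=\Psi$ modulo $J_B^0$.

Take an admissible $J_1$ for $S=C^*(\Phi(C),\Psi(C))$ satisfying (3.2). The class $[\Phi,\Psi]$ sends $[u]$ to $[\Phi(u)\Psi(u)^*]$, which has determinant zero. Hence $[\Phi,\Psi]=0$. Apply (Q3), (Q4) and a diagonal argument. ∎

## 4. Paths of endomorphisms

Let $\phi=(\phi_t)_{t\in[0,1]}$ be a point-norm continuous path of non-zero endomorphisms of $A$. We view it as a homomorphism $A\to IA$, and also as a $C[0,1]$-linear endomorphism of $IA$. Write $\phi_{t\#}$ for the induced map on $X$.

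For $u\in U_k(\operatorname{Ped}A)$, the function $\operatorname{Det}\phi(u)$ is a continuous lift of $t\mapsto[\phi_t(u)]-[\phi_0(u)]$. So it depends only on $[u]\in K_1^\Delta(A)$. Denote it by $c^\phi[u]$. In particular, a flow on $A$ induces a flow on $\operatorname{Inv}(A)$.

Uniqueness of lifts gives, for $u\in U_k(\operatorname{Ped}IA)$,
$$(\operatorname{Det}\phi(u))(t)=c_t^\phi[u(0)]+\phi_{t\#}\big((\operatorname{Det}u)(t)\big). \tag{4.1}$$
It also shows that conjugation by a unitary in $\mathcal M(IA)$ preserves determinants. Such conjugation preserves ranks too, so (2.1) gives
$$c^\phi=c^\psi\quad\text{if }\phi,\psi:A\to IA\text{ are approximately unitarily equivalent.} \tag{4.2}$$

**Proposition 4.1.** *Let $Y$ be compact metric. Let $\phi:A\to IC(Y,A)$ be given by non-zero endomorphisms $\phi_{t,y}$ such that $K_1^\Delta(\phi_{t,y})$ is independent of $t$. Then there are $w_n\in U(I_0C(Y,A))$ with $w_n\phi_0(a)w_n^*\to\phi(a)$ for all $a\in A$.*

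*Proof.* Let $e\in D$ be strictly positive, and choose $b\in\operatorname{Ped}(A)_+$ with $\hat b\ge1$. The element $\phi(b)$ lies in the Pedersen ideal, hence in the algebraic ideal generated by $e$. So there is $M$ with
$$d_\sigma(\phi(e))\le\sigma(\phi(b))\le M\,d_\sigma(e)$$
for all densely finite traces $\sigma$. By (Q2), $\phi(e)\precsim e^{\oplus N}$ for some $N$.

Hence there are contractions $v_n\in IC(Y,A)$ such that $v_nv_n^*\in IC(Y,M_N(D))$ and $v_n^*v_n$ is a unit for $\phi((e-1/n)_+)$. Put $B=C(Y,M_{N+1}(D))$. Then $\Phi=v\phi(\cdot)v^*$ is a homomorphism $D\to(IB)_\infty$. It is large by simplicity of $A$ and compactness of $[0,1]\times Y\times T(D)$.

Let $u$ be a unitary matrix over the hereditary subalgebra generated by $(e-1/m)_+$. For $n\ge m$ put $u_n=1+v_n(\phi(u)-1)v_n^*$. The unitary dilation of $v_n$ conjugates $\phi(u)\oplus1$ to $u_n\oplus1$. So $\operatorname{Det}u_n=0$ at every $y$. By density, $\operatorname{Det}\circ\,\Phi=0$.

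Theorem 3.5 gives $w$ with $\Phi=\operatorname{Ad}w\circ\Phi_0$. The contraction $s=v^*w\,v(0)$ satisfies
$$s\phi_0(a)s^*=\phi(a),\qquad s^*s\,\phi_0(a)=\phi_0(a)\qquad(a\in D).$$
The same argument applies with $M_k(D)$ in place of $D$, for every $k$. Lemma 2.1(a) now gives unitaries $w_n\in U(IC(Y,A))$ with $\operatorname{Ad}w_n\circ\phi_0\to\phi$. Replace $w_n$ by $w_nw_n(0)^*$. ∎

**Proposition 4.2.** *Every continuous family $(\gamma_t)_{t\in[0,1]}$ of automorphisms of $\operatorname{Inv}(A)$ is induced by a path $\theta$ in $\operatorname{Aut}A$ with $\theta_0=\mathrm{id}$.*

*Proof.* The function $\gamma_t(1)(\tau)$ is continuous and strictly positive on $[0,1]\times T(D)$. So the maps $\gamma_t^{\pm1}$ are uniformly bounded on $X$. Choose $N>\sup_t\|\gamma_t(1)\|$, put $B=M_N(D)$, and let $\iota:D\to B$ be the corner inclusion.

*Step 1: a map into the sequence algebra.* By (Q1) there is $\bar\Psi:D\to(IB)^\infty$ whose traces are given by $a\mapsto(t\mapsto\gamma_t\hat a)$. After conjugating by a unitary of $B^\infty$, we have $\bar\Psi_0=\iota$.

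The quotient $(IB)_\infty/J_B^0$ is the pullback of $(IB)^\infty$ and $B_\infty$ over $B^\infty$. So $(\bar\Psi,\iota)$ is a large homomorphism from $D$ into this quotient. Consider the resulting extension of $D$ by an admissible $J_1$ satisfying (3.2). Its exponential map, followed by $\operatorname{Det}$, sends $x\in K_0(D)$ to $\gamma_t\rho(x)-\rho(x)=0$. By (Q3) the extension splits. This gives a lift $\Psi:D\to(IB)_\infty$ with $\Psi_0=\iota$.

The homomorphism $u\mapsto c[u]-\operatorname{Det}\Psi(u)$, defined on unitary matrices over $\operatorname{Ped}D$, kills exponentials. So it factors through $K_1(D)$. By Propositions 3.2 and 3.4 there is a large $\Phi$ with
$$\Phi_0=\iota,\qquad\operatorname{Det}\Phi(u)=c[u].$$

*Step 2: a path of endomorphisms.* All reindexings of $\Phi$ have these same properties. By Theorem 3.5 and (Q5), $\Phi$ is unitarily equivalent to a homomorphism $D\to IB$. Tensoring with $\mathcal K$ gives a path $\phi$ of endomorphisms of $A$ with $c^\phi=c$ and $\phi_0$ approximately inner.

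The family $(\gamma_t^{-1})$ is also continuous, with lifts $-\gamma_t^{-1}c_t$. It gives a path $\psi$ in the same way.

*Step 3: intertwining.* By (4.1), and by (4.2) applied to $\psi\circ\phi_0$ and $\psi$,
$$c_t^{\psi\phi}[u]=c_t^\psi[\phi_0(u)]+\gamma_t^{-1}c_t[u]=0 .$$
By Proposition 4.1, the path $(\psi_t\phi_t)$ is approximately unitarily equivalent to $\psi_0\phi_0$, and hence to the identity. The same holds for $(\phi_t\psi_t)$.

By (Q5), $\phi$ is approximately unitarily equivalent to an automorphism $\theta'$ of $IA$, which is necessarily $C[0,1]$-linear. Put $\theta_t=\theta_t'\theta_0'^{-1}$. Since $\theta_0'$ is approximately inner, (4.2) gives $c^\theta=c$. ∎

## 5. Almost central unitary paths

A *central sequence* is a sequence $g=(g_n)$ of unitaries in $\mathcal M(IA)$ with $\|[g_n,a]\|\to0$ for all $a\in A$. It is *stationary* if $g_n\in\mathcal M(A)$. Write $g\equiv g'$ if $\|(g_n-g_n')a\|\to0$ for all $a\in A$.

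Let $\mathbb T=\mathbb R/\mathbb Z$ and $\zeta(s)=e^{2\pi is}$. A central sequence defines
$$\Phi_g:C(\mathbb T,A)\to(IA)_\infty,\qquad\zeta^k\otimes a\mapsto(g_n^ka)_n .$$
This maps $C(\mathbb T,D)$ into $(ID)_\infty$.

Conversely, suppose that a contraction $v\in(ID)_\infty^\dagger$ commutes with $D$ and that $v^*va=vv^*a=a$ for $a\in D$. Lemma 2.1(a), applied to $v_n\otimes1$, gives a central sequence $g$ with $ga=va$ for $a\in D$.

It follows that every homomorphism $\Phi:C(\mathbb T,D)\to M_2(ID)_\infty$ extending the corner inclusion of $D$ has the form $\Phi_g\oplus0$. Indeed, take for $v$ a diagonal limit of the elements $\Phi(\zeta\otimes e_j)$, where $(e_j)$ is an approximate unit of $D$. If $\Phi$ maps into $M_2(D)_\infty$, we can take $g$ stationary.

Call $g$ *Haar* if
$$\sup_{t,\tau}|\tau(a\,g_n(t)^k\,b)|\to0\qquad(a,b\in D,\ k\ne0).$$
The same then holds for $a,b\in ID$. The stationary sequence $y=(e^{2\pi i\xi_n})_n$ is Haar.

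If $g$ is Haar, the traces of $\Phi_g(f)$ converge uniformly to $\int\hat f(s)\,ds$ for $f\in C(\mathbb T,D)$. Thus $\Phi_g\oplus0$ is large on $C(\mathbb T,D)$, and $\operatorname{Det}\circ\,\Phi_g$ factors through
$$K_1(C(\mathbb T,D))=K_1(D)\oplus K_0(D).$$
It vanishes on the first summand.

For $x=[q]-[q']\in K_0(D)$, with $q,q'$ projections over $(\operatorname{Ped}D)^\dagger$ of equal scalar part, fix the Bott loop $b_x(s)=e^{-2\pi isq'}e^{2\pi isq}$. Its determinant over $[0,s]$ is $s\rho(x)$. For any central sequence put
$$\Delta_g(x)=\operatorname{Det}\Phi_g(b_x)\in V .$$

**Lemma 5.1.** *(a) If $g$ is Haar and $\Delta_g=0$, then $g\equiv v\,g(0)v^*$ for a central sequence $v$ with $v(0)=1$.*

*(b) Every homomorphism $K_0(D)\to V$ equals $\Delta_g$ for a Haar sequence $g$ with $g(0)=y$.*

*Proof.* (a) Theorem 3.5 gives a unitary conjugating $\Phi_{g(0)}\oplus0$ to $\Phi_g\oplus0$. It commutes with $D\oplus0$, so its upper left entry gives a central sequence $v$ as above, with $v(0)\equiv1$. Replace $v$ by $v\,v(0)^*$.

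(b) Apply Propositions 3.2 and 3.4 with $\Psi=\Phi_y\oplus0$. This gives a Haar sequence $g$ with the required $\Delta_g$ and $g(0)\equiv y$. Replace $g$ by $g\,g(0)^*y$. ∎

**Proposition 5.2.** *Let $w$ be a central sequence with $w(0)=1$. Let $F_n\subset A$ be finite and $\varepsilon_n>0$. There is a central sequence $w'$ with $w'(0)=1$ such that*
$$\|\operatorname{Ad}w_n'(a)-\operatorname{Ad}w_n(a)\|<\varepsilon_n\quad(a\in F_n),\qquad w'(1)\equiv e^{2\pi ih_1}\cdots e^{2\pi ih_4}.$$
*Here the $h_j$ are sequences of self-adjoint contractions in $\mathcal M(A)$ which asymptotically commute with $A$.*

*Proof.* If $y'$ is a sufficiently sparse subsequence of $y$, then $g=wy'$ is Haar.

Using a linear section of the quotient map onto $V$, write $-\Delta_g=(\lambda_n)_n$ with homomorphisms $\lambda_n:K_0(D)\to L$. For each $n$, Lemma 5.1(b) gives a Haar sequence $g^{(n)}$ with $g^{(n)}(0)=y$ and $\Delta_{g^{(n)}}=\lambda_n$. Put
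$$g_n'=g^{(n)}_{m(n)},\qquad y_n''=y_{m(n)} .$$

The invariant $\Delta$ is computed term by term. Indeed, $b_x=1+\sum_{|j|\le1}\zeta^j\otimes a_ja_j'$ with $a_j,a_j'\in M_k(D)$, and $\Phi_g(b_x)$ is represented by the polar parts of $1+\sum_ja_jg_n^ja_j'$. So if $m(n)$ grows fast enough, then:

- $g'$ is central, $gg'\equiv g'g$, and $\Delta_{g'}=-\Delta_g$;
- $\tau(a\,g_n(t)^kg_n'(t)^l\,b)\to0$ uniformly in $t$ and $\tau$, for $a,b\in D$ and $(k,l)\ne(0,0)$.

Thus $(g,g')$ defines a homomorphism $C(\mathbb T^2,D)\to(ID)_\infty$ whose traces are asymptotically independent of $t$. Its determinant factors through $K_1(C(\mathbb T^2,D))$. In that group $[b_x(s+s')]=[b_x(s)]+[b_x(s')]$. Hence $gg'$ is Haar and $\Delta_{gg'}=\Delta_g+\Delta_{g'}=0$.

By Lemma 5.1(a), $gg'\equiv v\,y'y''v^*$. Put
$$w'=gg'(y'y'')^*=w\cdot y'g'y''^*y'^* .$$
Then $w'(1)\equiv(v(1)y'v(1)^*)(v(1)y''v(1)^*)\,y''^*y'^*$, which has the required form. Finally, we were free to choose $y_n'$, $g_n'$ and $y_n''$ commuting with $F_n$ to within $\varepsilon_n/4$. ∎

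In the next theorem, the neighbourhood $\mathcal N$ does not depend on the accuracy $(G,\eta)$ to which $\phi$ is implemented. The intertwining argument needs exactly this.

**Theorem 5.3.** *Let $F\subset A$ be a compact set of contractions and $\varepsilon>0$. There is a neighbourhood $\mathcal N$ of $\mathrm{id}$ in $\operatorname{Aut}A$ with the following property. Let $\phi$ be a path in $\mathcal N$ with $\phi_0=\mathrm{id}$ and $K_1^\Delta(\phi_t)=\mathrm{id}$. Let $G\subset A$ be finite and $\eta>0$. Then there are $w,z\in U(I_0A)$ with $w(1)=z(1)$ such that, for all $s,t$,*
$$\|\operatorname{Ad}w(t)(a)-\phi_t(a)\|<\eta\qquad(a\in G),$$
$$\|[w,a]\|<\varepsilon,\qquad\|[z,a]\|<\varepsilon,\qquad\|(z(s)-z(t))a\|<8\pi|s-t|+\varepsilon\qquad(a\in F).$$
*If $F=\emptyset$ we can take $\mathcal N=\operatorname{Aut}A$.*

*Proof.* The last sentence is Proposition 4.1, with $z=w$.

Suppose the theorem fails. Then there are counterexamples $(\phi^n,G_n,\eta_n)$ with $\phi_t^n\to\mathrm{id}$ uniformly in $t$. We may assume that $\eta_n\to0$ and that the $G_n$ increase with dense union.

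By Proposition 4.1, choose $w_n$ implementing $\phi^n$ on $G_n$ to within $\eta_n/2$. These form a central sequence. By Proposition 5.2 we may assume, at the cost of another $\eta_n/2$, that
$$w(1)=e^{2\pi ih_1}\cdots e^{2\pi ih_4}\,r\quad\text{with }r\equiv1 .$$

We contract $r$ as in the Dixmier–Douady argument. Let $\mathcal K$ act on $L^2[0,1]$. Let $S_t$ be the rescaling isometry onto $L^2[0,t]$, and let $S_0=0$. Then
$$\tilde r_n(t)=1+S_t(r_n-1)S_t^*$$
is a strictly continuous unitary path from $1$ to $r_n$. For $a\in A$ the set $\{S_t^*a:t\in[0,1]\}$ is compact, so $\tilde r\equiv1$. Put
$$z_n(t)=e^{2\pi ith_{1,n}}\cdots e^{2\pi ith_{4,n}}\,\tilde r_n(t).$$
For large $n$, the multiplier paths $w_n$ and $z_n$ satisfy all the inequalities.

These two paths have the same endpoints, so together they form a unitary in $\mathcal M(C(\mathbb T,A))$. By Lemma 2.1(a), approximate it strictly by $u\in U(C(\mathbb T,A))$. The two halves of the loop $u\,u(0)^*$ then satisfy the conclusion for $(\phi^n,G_n,\eta_n)$. This is a contradiction. ∎

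## 6. Classification

Fix a sequence $(a_j)_{j\ge1}$ dense in the unit ball of $A$. Give the set of flows the metric $\sum_j2^{-j}\max_{|t|\le1}\|\alpha_t(a_j)-\beta_t(a_j)\|$.

**Lemma 6.1.** *Let $\alpha$ be a Rokhlin flow, $F$ a compact set of contractions, and $\varepsilon>0$. There is a neighbourhood $\mathcal V$ of $\alpha$ with the following property. Let $\beta\in\mathcal V$ agree with $\alpha$ on $K_1^\Delta$, and let $\mathcal W$ be a neighbourhood of $\beta$. Then there are $x\in U(A)$ and an $\alpha$-cocycle $d$ such that $\operatorname{Ad}x\circ\alpha^d\circ\operatorname{Ad}x^*\in\mathcal W$ and*
$$\|[x,a]\|<\varepsilon,\qquad\|(d_t-1)a\|<\varepsilon\qquad(a\in F,\ 0\le t\le1).$$
*If $F=\emptyset$, then $\mathcal V$ may consist of all flows.*

*Proof.* Choose $P\ge1$ with $8\pi/P<\varepsilon/2$. Let $\mathcal N$ be given by Theorem 5.3 for $\bigcup_{|s|\le P}\alpha_s(F)$ and $\varepsilon/4$. Let $\mathcal V$ consist of the flows $\beta$ with $\beta_s\alpha_{-s}\in\mathcal N$ for $0\le s\le P$.

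Given $\beta$, apply Theorem 5.3 to this path, with $[0,1]$ rescaled to $[0,P]$. Extend the resulting paths to $\mathbb R$ by
$$w_{P+s}=w_P\alpha_P(w_s),\qquad z_{P+s}=z_P\alpha_P(z_s).$$
The automorphisms $\pi_s=\operatorname{Ad}w_s\circ\alpha_s$ satisfy $\pi_{P+s}=\pi_P\pi_s$. By the choice of $(G,\eta)$ we can therefore make $\pi_s$ as close as we like to $\beta_s$, uniformly on $[-1,P+1]$.

On $E=C(\mathbb R/P\mathbb Z,A)$ consider the flow $\tilde\alpha_t(f)(s)=\alpha_t(f(s+t))$. Put
$$x(s)=\alpha_{-s}(w_s^*z_s),\qquad d_t(s)=\alpha_{-s}(z_s^*z_{s+t}).$$
Both are $P$-periodic, by the extension rule and because $w_P=z_P$. So $x\in U(E)$, and $d$ is a norm-continuous $\tilde\alpha$-cocycle in $U(E)$. We have $(x\,d_t\,\tilde\alpha_t(x^*))(s)=\alpha_{-s}(w_s^*w_{s+t})$. Hence, for $a\in A$,
$$(\operatorname{Ad}x\circ\tilde\alpha_t^d\circ\operatorname{Ad}x^*)(a)(s)=\pi_s^{-1}\pi_{s+t}(a).$$
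For $|t|\le1$ this is as close as we like to $\beta_t(a)$.

Let $a\in F$, $s\in[0,P]$ and $t\in[0,1]$. Then $\|[x(s),a]\|=\|[w_s^*z_s,\alpha_s(a)]\|<\varepsilon/2$. Also
$$\|(d_t(s)-1)a\|=\|(z_{s+t}-z_s)\alpha_s(a)\|<8\pi/P+\varepsilon/2<\varepsilon .$$
For $s+t\le P$ this is immediate. For $s+t>P$, bound the middle term by
$$\|(z_{s+t-P}-1)\alpha_{s-P}(a)\|+\|(z_P-z_s)\alpha_s(a)\| .$$

It remains to move from $E$ to $A$. Let $\ell_\alpha^\infty(A)$ be the algebra of bounded sequences on which $\alpha$ acts continuously. Rokhlin unitaries $g_n$ for $p=1/P$ give an equivariant homomorphism
$$\kappa:E\to\ell_\alpha^\infty(A)/c_0(A),\qquad e^{2\pi iks/P}\otimes a\mapsto(g_n^ka)_n ,$$
which fixes $A$. Lift $\kappa(x)$ to a unitary by polar decomposition.

The cocycle $\kappa(d)$ lifts too. Let $b$ be the polar part of $\int f(s)d_s\,ds$, where $f$ is a smooth probability density supported near $0$. Then $d_t\tilde\alpha_t(b)$ is the polar part of $\int f(s-t)d_s\,ds$. So $d_t'=b^*d_t\tilde\alpha_t(b)$ is a smooth cocycle, and it solves $\frac{d}{dt}d_t'=d_t'\,\tilde\alpha_t(ih)$ for some $h\in E_{sa}$. Lift $\kappa(b)$ and $\kappa(h)$, and solve the same equation over $\ell_\alpha^\infty(A)$.

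All the estimates above concern norm-compact families. They therefore hold for the $n$-th coordinates of the lifts once $n$ is large. ∎

**Proof of Theorem A for stable $A$.** Suppose $\beta=\sigma\alpha^u\sigma^{-1}$ with $\sigma=\lim\operatorname{Ad}x_n$. Then $\beta_t=\lim\operatorname{Ad}(x_nu_t\alpha_t(x_n^*))\circ\alpha_t$ uniformly on $[0,1]$. By (4.2), the flows agree on $K_1^\Delta$.

Conversely, suppose they agree on $K_1^\Delta$. Put $\alpha^0=\alpha$ and $\alpha^1=\beta$. We construct flows
$$\alpha^n=\sigma_n\circ(\alpha^{n\bmod2})^{u_n}\circ\sigma_n^{-1}$$
with $\sigma_n$ inner. All of them are Rokhlin flows and agree on $K_1^\Delta$.

Once $\alpha^n$ is defined, let
$$F_n=\{a_j,\ \sigma_n(a_j),\ \sigma_n(u_n(t)a_j):1\le j\le n,\ 0\le t\le1\}.$$
Let $\mathcal V_n$ be given by Lemma 6.1 for $(\alpha^n,F_n,2^{-n})$. For $n\ge1$ shrink it to have diameter at most $2^{-n}$. As $F_0=\emptyset$, we have $\alpha^1\in\mathcal V_0$.

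Suppose $\alpha^{n+1}\in\mathcal V_n$. Lemma 6.1 gives $x$ and $d$ with
$$\alpha^{n+2}:=\operatorname{Ad}x\circ(\alpha^n)^d\circ\operatorname{Ad}x^*\in\mathcal V_{n+1}.$$
Put $\sigma_{n+2}=\operatorname{Ad}x\circ\sigma_n$ and $u_{n+2}(t)=\sigma_n^{-1}(d_t)u_n(t)$.

For $j\le n$ and $t\in[0,1]$, each of
$$\sigma_n(a_j),\qquad\sigma_n^{-1}(a_j),\qquad u_n(t)a_j,\qquad u_n(t)^*a_j$$
changes by less than $2^{-n}$ when $n$ is replaced by $n+2$. So along even $n$, and along odd $n$, the $\sigma_n$ converge to approximately inner automorphisms $\sigma$ and $\sigma'$. Likewise the $u_n$ converge strictly, uniformly on $[0,1]$ and hence on compact sets, to cocycles $u$ and $u'$. The distance from $\alpha^n$ to $\alpha^{n+1}$ tends to zero. Therefore $\sigma\alpha^u\sigma^{-1}=\sigma'\beta^{u'}\sigma'^{-1}$. ∎

**Proof of Theorem B for stable $A$.** Necessity follows from functoriality.

For sufficiency, conjugate one flow by an automorphism of $A$, so that the Elliott part of $\Gamma$ becomes the identity. Then $\Gamma-\mathrm{id}$ on $K_1^\Delta(A)$ is given by a homomorphism $K_1(A)\to X/\rho(K_0(A))$.

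Let $X_0$ be the linear span of $\rho(K_0(A))$. Compose this homomorphism with the quotient map to $X/X_0$ and a linear section, obtaining $\lambda:K_1(A)\to X$. The family $\Gamma_s=\mathrm{id}+\mathrm{Th}\circ s\lambda$ is continuous. By Proposition 4.2, $\Gamma_1$ is induced by some $\theta\in\operatorname{Aut}A$.

The difference $\Gamma-\Gamma_1$ factors through $K_1(A)$ and takes values in $\mathrm{Th}(X_0)$. Both flows act trivially on both of these groups. So $\Gamma_1$ also intertwines the flows. Theorem A now applies to $\theta\alpha\theta^{-1}$ and $\beta$. The resulting cocycle conjugacy induces the original Elliott part of $\Gamma$. ∎

## 7. The range of the invariant

Let $\theta$ be a path in $\operatorname{Aut}A$ with $\theta_0=\mathrm{id}$, inducing $\gamma_t$ and $c_t$. For $u\in U_k(D_\infty)$, represented by $u_n\in U_k(\operatorname{Ped}D)$, put
$$\chi(u)=(c[u_n])_n\in V .$$
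Since $c_t[e^{2\pi ih}]=\gamma_t\hat h-\hat h$, this is a well-defined homomorphism, and it induces $\chi:K_1(J_D)\to V$. For $p\in\mathbb R$, define automorphisms of $C(\mathbb T,A)$ by
$$\Theta_t^p(f)(s)=\theta_t(f(s+pt)).$$

**Lemma 7.1.** *Let $g$ be a stationary central sequence, and put $G_n(t)=e^{2\pi ipt}\theta_t^{-1}(g_n)$. Then, in $V$,*
$$\gamma_t\Delta_G(x)=pt\,\rho(x)-\chi(\Phi_g(b_x))\qquad(x\in K_0(D)).$$
*If $g$ is Haar, so is $G$.*

*Proof.* Let $E=IC(\mathbb T,A)$, and extend $\Phi_g$ to a $C[0,1]$-linear homomorphism $j:E\to(IA)_\infty$. Checking on $\zeta^k\otimes a$ gives
$$\theta\circ\Phi_G=j\circ\Theta^p .$$

The elements $f\in E$ for which $j(f)$ has representatives $f_n\in\operatorname{Ped}IA$ of bounded rank form a dense ideal. This ideal contains $\operatorname{Ped}E$. Each functional
$$f\mapsto\lim_\omega\tau_n(f_n(t_n))\qquad(\tau_n\in T(D),\ t_n\in[0,1]) \tag{7.1}$$
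is thus a well-defined positive trace on $\operatorname{Ped}E$. Consequently $\hat f=0$ implies $\hat f_n\to0$ uniformly.

Write $\Theta^p(b_x)=b_x\prod_le^{2\pi ih_l}$, with self-adjoint $h_l\in M_k(\operatorname{Ped}E)$ vanishing at $t=0$. The class of $\theta_t(b_x(s+pt))$ in $K_1^\Delta(A)$ is $\mathrm{Th}((s+pt)\rho(x))$. Uniqueness of lifts gives
$$\sum_l\hat h_l(t,s)=pt\,\rho(x).$$
The right side is also the trace of $t\mapsto pt\,a$, where $a\in\operatorname{Ped}D$ and $\hat a=\rho(x)$. This element is fixed by $j$. By the previous paragraph, $j\Theta^p(b_x)$ therefore has unitary representatives, differing from $1$ by bounded rank, whose determinants tend to $pt\,\rho(x)$.

Now let $u_n\in U_k(\operatorname{Ped}ID)$ represent $\Phi_G(b_x)$. Then $\theta(u_n)$ also represents $j\Theta^p(b_x)$, and $\operatorname{rk}(\theta(u_n)-1)$ is bounded. By (4.1) its determinant is $c_t[u_n(0)]+\gamma_t\operatorname{Det}u_n$. Comparing by (2.1) proves the formula.

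If $g$ is Haar, the traces (7.1) are invariant under rotation of $\mathbb T$ on the full corner $IC(\mathbb T,D)$, and hence on $\operatorname{Ped}E$. So they vanish on $\Theta^p(\zeta^k\otimes a)$ for $a\in\operatorname{Ped}D$ and $k\ne0$. As the maps $\gamma_t^{-1}$ are uniformly bounded on $X$, it follows that $G$ is Haar. ∎

**Necessity of (R).** Let $\theta$ be a Rokhlin flow, and let $g$ be a sequence of Rokhlin unitaries for $p$. Then $G\equiv g$, so $\Delta_G=0$. Lemma 7.1 gives $\chi(\Phi_g(b_x))=pt\,\rho(x)$, which is (R).

From now on, $\gamma$ is a flow on $\operatorname{Inv}(A)$ satisfying (R). A *lift* of $\gamma$ is a path $\theta:[0,1]\to\operatorname{Aut}A$ which starts at $\mathrm{id}$ and induces $\gamma$. We extend each lift to $\mathbb R$ by $\theta_{1+t}=\theta_1\theta_t$. Lifts exist by Proposition 4.2.

**Lemma 7.2.** *For each $p$ there is a stationary Haar sequence $g$ with $\chi(\Phi_g(b_x))=pt\,\rho(x)$ for all $x\in K_0(D)$.*

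*Proof.* Lemma 3.3, with $E=M_N(D)$ and $f=0$, shows that $c(k)\in\chi(K_1(J_D))$ for every $k\in K_1^\Delta(A)$.

Enumerate $K_0(D)=\{x_1,x_2,\dots\}$. Apply (R) to a basis of $\langle x_1,\dots,x_m\rangle$ modulo torsion. This gives a homomorphism $\mu_m:\langle x_1,\dots,x_m\rangle\to K_1(J_D)$ with $\chi\mu_m(x_i)\in L$ and
$$\|\chi\mu_m(x_i)-pt\,\rho(x_i)\|<1/m\qquad(i\le m).$$
Represent $\mu_m(x_i)$ by $u^{m,i}\in U(J_D)$. Whenever $x_i+x_j=x_l$ with $i,j,l\le m$, the unitary $u^{m,i}u^{m,j}(u^{m,l})^*$ is a product of $\ell$ short exponentials over $J_D$.

The number $\ell$ is universal. So choosing a sufficiently late coordinate for each $m$ gives unitaries $u^i\in U(J_D)$ which satisfy all these relations. Then $\mu(x_i)=[u^i]$ defines a homomorphism $K_0(D)\to K_1(J_D)$ with $\chi\mu(x)=pt\,\rho(x)$.

Proposition 3.2, applied to $\Phi_y\oplus0$, gives a stationary Haar sequence $g$ with
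$$\chi(\Phi_g(b_x))=\chi\mu(x)+\chi(\Phi_y(b_x)).$$
The last term is zero. Indeed, $\Phi_y$ extends to $C([0,1],D)$ by means of $(\xi_n)$. There $b_x$ is a product of exponentials of total trace $s\rho(x)$. So $\Phi_y(b_x)$ is a product of exponentials whose total trace tends to $\rho(x)/2$, which $\gamma$ fixes. ∎

For a lift $\theta$ and a finite set $F\subset A$, put
$$\operatorname{def}(\theta,F)=\sup\{\|\theta_s\theta_t(a)-\theta_{s+t}(a)\|:a\in F,\ 0\le s\le1,\ |t|\le1\}.$$
An *inner perturbation* of $\theta$ is a lift equal to $\operatorname{Ad}w(t)\circ\theta_t$ on $[0,1]$, for a unitary $w\in\mathcal M(IA)$.

**Lemma 7.3.** *Suppose $\operatorname{def}(\theta,F)<\varepsilon$. There is an inner perturbation $\theta'$ with $\|\theta_t'(a)-\theta_t(a)\|<\varepsilon$ for $a\in F$ and $|t|\le1$, which can be chosen to have either one of the following properties.*

*(a) Given $p$, there is a unitary $g\in\mathcal M(A)$ with $\operatorname{def}(\theta',F\cup gF)<\varepsilon$ and*
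$$\|[g,a]\|<\varepsilon,\qquad\|\theta_t'(ga)-e^{2\pi ipt}g\,\theta_t'(a)\|<\varepsilon\qquad(a\in F,\ |t|\le1).$$

*(b) Given a finite set $F'$ and $\varepsilon'>0$, we have $\operatorname{def}(\theta',F')<\varepsilon'$.*

*Proof.* (a) Take $g$ from Lemma 7.2. By Lemma 7.1, $G$ is Haar and $\Delta_G=0$. By Lemma 5.1(a), $G\equiv vgv^*$ with $v(0)=1$. Define inner perturbations $\theta_t^n=\theta_t\circ\operatorname{Ad}v_n(t)$ for $t\in[0,1]$.

Let $(j_n)$ be a linear contractive lift of $\Phi_g:C(\mathbb T,A)\to A_\infty$. Checking on $\zeta^k\otimes a$ gives
$$\|\theta_t^n(j_n(f))-j_n(\Theta_t^pf)\|\to0 \tag{7.2}$$
uniformly for $t\in[0,1]$. Since $\Theta_{1+t}^p=\Theta_1^p\Theta_t^p$, this holds uniformly on compact subsets of $\mathbb R$.

For $f=1\otimes a$ and for $f=\zeta\otimes a$ we have
$$\|\Theta_s^p\Theta_t^pf-\Theta_{s+t}^pf\|=\|\theta_s\theta_t(a)-\theta_{s+t}(a)\| .$$
So $\theta^n$ and $g_n$ have the required properties for large $n$.

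(b) Make the same construction with $p=1$. The formula
$$\Xi_t(f)(s)=\theta_s^{-1}\theta_{s+t}(f(s+t))$$
is periodic in $s$ and defines a flow on $C(\mathbb T,A)$. It is obtained from $\Theta_t^1$ by composing with the fibrewise automorphisms $\theta_s^{-1}\theta_{s+t}\theta_t^{-1}$. These equal $\mathrm{id}$ at $t=0$. They act trivially on $K_1^\Delta$, because $\gamma$ is a flow.

Proposition 4.1 with $Y=\mathbb T$ gives $W_m\in U(I_0C(\mathbb T,A))$ with $\operatorname{Ad}W_m(t)\circ\Theta_t^1\to\Xi_t$ uniformly on $[0,1]$. Apply the $C[0,1]$-linear extension of $\Phi_g$ to $W_m$, and represent the result by unitaries $W_{m,n}\in U(I_0A)$. If $m(n)\to\infty$ slowly enough, then
$$\theta_t'^{\,n}=\operatorname{Ad}W_{m(n),n}(t)\circ\theta_t^n$$
satisfies (7.2) with $\Xi$ in place of $\Theta^p$. Again this extends from $[0,1]$ to compact subsets of $\mathbb R$.

Since $\Xi$ is a flow, $\operatorname{def}(\theta'^{\,n},F')\to0$. For $a\in F$ and $|t|\le1$ we have
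$$\|\Xi_t(1\otimes a)-1\otimes\theta_t(a)\|\le\operatorname{def}(\theta,F)<\varepsilon .$$
So $\theta'^{\,n}$ works for large $n$. ∎

**Proof of Theorem C for stable $A$.** It remains to prove sufficiency. Let $(p_m)$ list every rational number infinitely often. Start with any lift $\theta^1$ and $F_1=\{0\}$.

Suppose $\operatorname{def}(\theta^m,F_m)<2^{-m}$. Apply Lemma 7.3(a) with $p_m$ and $\varepsilon=2^{-m}$, obtaining a unitary $g_m$. Put
$$F_{m+1}=F_m\cup g_mF_m\cup\{a_m\}.$$
Then apply Lemma 7.3(b) on $F_m\cup g_mF_m$, with the same $\varepsilon$, to obtain $\theta^{m+1}$ with $\operatorname{def}(\theta^{m+1},F_{m+1})<2^{-m-1}$.

On $F_m$, the maps $\theta_t^m$ and $\theta_t^{m+1}$ differ by less than $2^{1-m}$ for $|t|\le1$. So $\theta_t^m$ converges pointwise, uniformly for $|t|\le1$, to an isometric endomorphism $\alpha_t$. These satisfy
$$\alpha_s\alpha_t=\alpha_{s+t}\qquad(0\le s\le1,\ |t|\le1,\ s+t\le1).$$
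In particular $\alpha_s\alpha_{-s}=\mathrm{id}$, so they are automorphisms, and they extend to a flow $\alpha$.

On $[0,1]$, $\alpha$ is a limit of inner perturbations of $\theta^1$. By (4.2) it induces $\gamma$.

For $a\in F_m$ and $|t|\le1$, both $\|[g_m,a]\|$ and $\|(\alpha_t(g_m)-e^{2\pi ip_mt}g_m)\alpha_t(a)\|$ are $O(2^{-m})$. Passing to a subsequence with $p_m\to p$ gives Rokhlin unitaries for any $p\in\mathbb R$. ∎

## 8. Unital algebras and the corollary

Let $A$ be unital and put $e=1\otimes e_{11}\in A\otimes\mathcal K$. Replacing $\alpha$ by $\alpha\otimes\mathrm{id}$ preserves the Rokhlin property and the invariant. This gives necessity in Theorems A, B and C.

For sufficiency in Theorems A and B, the stable case gives a cocycle conjugacy $(\sigma,u)$ of the stabilizations with $[\sigma(e)]=[e]$. Since $A$ has stable rank one [R], we may compose with an inner automorphism and assume $\sigma(e)=e$. Both stabilized flows fix $e$, so $u_t$ commutes with $e$. Now compress by $e$. If $\sigma$ is approximately inner, so is its compression.

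For sufficiency in Theorem C, take a Rokhlin flow on $A\otimes\mathcal K$ inducing $\gamma$, with generator $\delta$. After an inner conjugation, $e$ lies in the domain of $\delta$. Adding the inner derivation of $[e,\delta(e)]$ gives a cocycle perturbation which fixes $e$. Its restriction to $A$ is a Rokhlin flow inducing $\gamma$. ∎

**Proof of Corollary D.** (1) Here $\rho(K_0(A))$ spans a dense subspace of $X$, so every flow on $\operatorname{Inv}(A)$ is trivial on $X$. Then $c_t$ factors through $K_1(A)$ and is additive in $t$. So the flows on $\operatorname{Inv}(A)$ are exactly
$$\gamma_t=\mathrm{id}+\mathrm{Th}\circ t\,r,\qquad r\in\operatorname{Hom}(K_1(A),X).$$
For a flow induced from $A$, the map $r$ is the rotation map.

Condition (R) says that the closed subgroup $\overline{r(K_1(A))}$ contains every line $\mathbb R\rho(x)$. This means that it equals $X$. Every automorphism of the Elliott invariant extends to $\operatorname{Inv}(A)$, because $K_1^\Delta(A)\to K_1(A)$ splits. Now apply Theorems B and C.

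(2) Here $X=\mathbb R$ and $K_1(A)=\mathbb Z^2$. A homomorphism $\mathbb Z^2\to\mathbb R$ has dense range exactly when it is injective. Its $GL_2(\mathbb Z)$-orbit is then determined by its image.

(3) Flows fix $\rho(K_0(A))$, so $\rho=0$ is necessary. If $\rho=0$, then (R) is vacuous and $K_1^\Delta(A)\cong X\oplus K_1(A)$. Theorem C realizes the flow $e^{\lambda t}\oplus\mathrm{id}$.

Conversely, let $\gamma$ be any flow with $\gamma_t=e^{\lambda t}$ on $X$. The map $\gamma_1-\mathrm{id}:K_1^\Delta(A)\to X$ is invertible on $X$, so its kernel is a $\gamma$-invariant complement of $X$. This complement maps isomorphically onto $K_1(A)$, so $\gamma$ fixes it pointwise. Hence any two such flows are conjugate by an automorphism with trivial Elliott part, and Theorem B applies. ∎
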